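\documentclass[12pt]{article}
\usepackage{amssymb, amsfonts, amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{lemma}[theorem]{\bf Lemma}
\def\qed{\unskip\nobreak\hfill$\square$\vspace{1.5ex}}

\begin{document}
\title{The half-space theorems for minimal surfaces of unbounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the exact curvature condition under which the half-space theorems hold for complete minimal surfaces in $\R^3$ that need not be proper. Consider those with $K\geq -G(r)$, where $r$ is the intrinsic distance to a point and $G$ is nondecreasing. If $\int^\infty dt/(t\sqrt{G(t)})$ diverges, then any two disjoint such surfaces are parallel planes. If it converges, then there is a non-flat one inside a slab. In particular, Calabi's second conjecture for surfaces holds when $|K|=O(\log^2r)$ and fails when $|K|=O(\log^{2+\epsilon}r)$. We also determine, for every $G$, the slowest possible growth of a coordinate function.
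\end{abstract}

\section{Introduction}

For surfaces, the second of the two conjectures of Calabi \cite{calabi} says that a complete non-flat minimal surface in $\R^3$ cannot lie between two parallel planes. Jorge and Xavier \cite{JX} disproved it, and Nadirashvili \cite{N} later found an example inside a ball. This led Yau \cite{Y} to ask for the precise asymptotic behavior of bounded examples, whose curvature must be unbounded. The same question arises for the second conjecture: how much curvature does a counterexample need?

The conjecture is true for several classes of surfaces. Hoffman and Meeks \cite{HM} proved that a proper minimal surface in a half-space is a plane. They also obtained the \emph{strong} half-space theorem, according to which two disjoint proper minimal surfaces are parallel planes. By Colding and Minicozzi \cite{CM}, this covers complete embedded surfaces of finite topology. Xavier \cite{X} showed that, in the half-space theorem, properness may be replaced by completeness and \emph{bounded} curvature. The strong theorem for bounded curvature is due to Bessa, Jorge and Oliveira-Filho \cite{BJO} and to Rosenberg \cite{R}. See \cite{MR} for related maximum principles at infinity and \cite{BJP} for recurrent surfaces. As far as we know, no unbounded rate of curvature growth was known to suffice in these theorems, and no rate was known to be optimal.

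For regions that are curved in some direction there is a general tool, the Omori--Yau maximum principle \cite{PRS}. Al\'{\i}as, Bessa and Dajczer \cite{ABD} used it to show that a minimal hypersurface in a solid circular cylinder is neither proper nor stochastically complete. That argument needs a strictly subharmonic function, and a half-space provides only a harmonic one.

In this paper we give a necessary and sufficient condition on the curvature growth. It is the same for the slab, the half-space and the strong half-space theorems, and the critical rate is logarithmic. To prove the half-space theorems we penalize the height, or the distance between two surfaces, by the conformal factor of a large geodesic ball. Along the way we use the conformal metric of Fischer-Colbrie \cite{FC}, and a coupling of two minimal surfaces like the one in Neel's work \cite{Ne}. The examples are not obtained from Runge's theorem. We join flat sheets by catenoidal necks, as is usual in gluing constructions (see e.g.\ \cite{T}), but we pass to the universal cover and let the sizes vary. The resulting approximate solution is corrected by one linear $\bar\partial$-equation for its spinor \cite{KS}.

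\section{The results}

All surfaces are connected and immersed. Throughout, $G\colon[0,\infty)\to[1,\infty)$ is a continuous nondecreasing function and
$$
\Lambda(R)=\int_1^R\frac{dt}{t\sqrt{G(t)}}.
$$
We denote by $\mathcal M(G)$ the class of complete minimal surfaces $\varphi\colon M\to\R^3$ whose Gaussian curvature satisfies $K\geq -G(r)$, where $r$ is the intrinsic distance to some point $o\in M$.

\begin{theorem}\label{main}
The following are equivalent.
\begin{enumerate}
\item[(a)] $\Lambda(\infty)=\infty$.
\item[(b)] Any two surfaces in $\mathcal M(G)$ with disjoint images are parallel planes.
\item[(c)] Any surface in $\mathcal M(G)$ contained in a half-space is a plane.
\item[(d)] Any surface in $\mathcal M(G)$ contained in a slab is a plane.
\end{enumerate}
\end{theorem}

The function $\Lambda$ has a geometric meaning: it is the slowest rate at which a coordinate of a non-flat surface in $\mathcal M(G)$ can grow.

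\begin{theorem}\label{height}
\begin{enumerate}
\item[(a)] There is an absolute constant $c>0$ such that, for every non-flat $\varphi\in\mathcal M(G)$ and every unit vector $e$, there is a constant $C$ with
$$
\max_{r\leq R}\,\langle\varphi,e\rangle\geq c\,\Lambda(R)-C\quad\mbox{for all } R\geq1.
$$
\item[(b)] There are a non-flat conformal immersion $\varphi\colon\D\to\R^3$ in $\mathcal M(G)$ and a constant $C$ such that
$$
|\varphi_3|\leq C\big(1+\Lambda(1+r)\big).
$$
\end{enumerate}
\end{theorem}

For constant $G$, part (a) is a quantitative form of Xavier's theorem: no coordinate grows at a slower rate than the height of the catenoid. For powers of the logarithm we have the following.

\begin{corollary}\label{cor}
If two disjoint complete minimal surfaces in $\R^3$ satisfy $K\geq -C\log^2(2+r)$, then they are parallel planes. For every $\epsilon>0$ there is a complete non-flat minimal surface in a slab with $K\geq-\log^{2+\epsilon}(3+r)$.
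\end{corollary}

The last surfaces satisfy the Omori--Yau principle and are stochastically complete \cite{PRS}, so neither property can replace properness in the half-space theorem. We do not claim that they are embedded. The restriction to surfaces is essential, since in $\R^n$, $n\geq4$, the catenoid has bounded curvature and lies in a slab; see \cite{AM} for non-proper examples.

\section{The proofs}

Unless we say otherwise, $c$ and $C$ denote positive absolute constants that may change from line to line. Since $G$ is nondecreasing, $\mathcal M(G)$ is closed under passing to the universal cover. We may therefore assume that all surfaces are simply connected, and hence Cartan--Hadamard. We write $B(p,s)$ for geodesic balls and $B_R=\{r\leq R\}$. If $N$ is the Gauss map, $e$ is a unit vector and $\nu=\langle N,e\rangle$, then
\begin{equation}\label{basic}
\Delta\varphi=0,\quad |\nabla\langle\varphi,e\rangle|^2=1-\nu^2,\quad \|dN\|=\sqrt{-K},\quad \Delta\nu^2=K(6\nu^2-2).
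\end{equation}

Our first ingredient is a potential for the curvature which has bounded gradient and grows by a definite amount.

\begin{lemma}\label{potential}
There is an absolute constant $C_0$ with the following property. Let $M$ be a complete non-flat minimal surface and let $R$ be large, depending on $M$. Assume that $S\geq R^2$, $1/R\leq a\leq1$, $p\in B_R$ and $K\geq-a^{-2}$ on $B(p,S+1)$. Then there is a smooth function $\psi$ on $\bar B(p,S)$ such that
\begin{enumerate}
\item[(i)] $\Delta\psi<-K$ and $|\nabla\psi|\leq C_0/a$,
\item[(ii)] $\psi\geq-C_0\log R$ everywhere and $\psi\geq\log S-C_0\log R$ on $\partial B(p,S)$,
\item[(iii)] $\psi(p)\leq\frac25\log S+C_0\log R$.
\end{enumerate}
\end{lemma}

\noindent{\it Proof:} Let $z\colon B(p,S+1)\to\D$ be a conformal diffeomorphism with $z(p)=0$, and write the metric as $e^{2\psi}|dz|^2$. Then $\Delta\psi=-K$. It suffices to prove the other assertions for this function, since we may then subtract $|\varphi-\varphi(p)|^2/S^2$.

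Let $d$ be the distance to $p$. As $\log d-\log|z|$ is subharmonic, we have
\begin{equation}\label{schwarz}
|z|\geq d/(S+1)\quad\mbox{and}\quad e^{\psi(p)}\leq S+1.
\end{equation}
Given $q\in\bar B(p,S)$, uniformize $B(q,a)$ by $\zeta$ with $\zeta(q)=0$, and write the metric there as $e^{2\phi}|d\zeta|^2$. Comparing Green's functions with those for constant curvature $0$ and $-a^{-2}$ gives $a\leq e^\phi\leq a\sinh1$ on the boundary. As $\phi$ is subharmonic, $0\leq 4\phi_{\zeta\bar\zeta}=-Ke^{2\phi}\leq C$. Hence $|\phi-\log a|+|\phi_\zeta|\leq C$ at $\zeta=0$. Now $\psi=\phi-\log|z'|$, where $z=z(\zeta)$ is univalent. Bieberbach's inequality $|z''(0)|\leq4|z'(0)|$ gives the gradient bound. The Schwarz--Pick lemma gives $|z'(0)|\leq2(1-|z(q)|)$, which together with (\ref{schwarz}) yields (ii).

We turn to (iii). The total curvature of $M$ is at least $4\pi$ in absolute value \cite{O}. So, for $R$ large, there is $s\in[a,2R]$ with $\int_{B(p,s)}|K|=3\pi$. The geodesic curvature $k$ of $\partial B(p,s)$ has integral $5\pi$ and satisfies $0<k\leq2R$. Along the outer normal geodesics, the length element at distance $t$ has grown by a factor of at least $1+kt$. Applying the Cauchy--Schwarz inequality along them, we see that the capacity of $\bar B(p,s)$ in $B(p,S+1)$ is at least
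$$
\int_{\partial B(p,s)}\frac{k}{\log(1+k(S+1))}\geq\frac{5\pi}{\log(3RS)}.
$$
The capacity of $\{|z|\leq\varrho\}$ in $\D$ is $2\pi/\log(1/\varrho)$. Therefore
\begin{equation}\label{big}
\max_{\bar B(p,s)}|z|\geq(3RS)^{-2/5}.
\end{equation}

Let $B'=B(p,s+R^{-4})$. The length $\ell(t)$ of $\partial B(p,t)$ satisfies $\ell'=2\pi+\int_{B(p,t)}|K|$ and $\ell''\leq R^2\ell\leq R^2t\ell'$. Hence $\int_{B'}|K|\leq4\pi$ for $R$ large, and any geodesic circle of radius $t$ in $B'$ has length at most $6\pi t$. If $B(q,2t)\subset B'$, the annulus $B(q,2t)\setminus \bar B(q,t)$ thus has modulus at least $(\log2)/6\pi$. By Gr\"otzsch's theorem, $B(q,t)$ has diameter at most $C$ in the hyperbolic metric of $B'$. Every radius of $\bar B(p,s)$ is covered by $C\log R$ such balls. So, if $w$ uniformizes $B'$ with $w(p)=0$, then $1-|w|\geq R^{-C}$ on $\bar B(p,s)$.

Koebe's growth theorem now gives $|z|\leq R^C|dz/dw|(p)$ on $\bar B(p,s)$. As in (\ref{schwarz}), the conformal factor of $w$ at $p$ is at most $3R$. By (\ref{big}), we obtain $e^{\psi(p)}\leq3R\cdot R^C(3RS)^{2/5}$. \qed

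Fix an integer $m\geq20C_0+40$ and put $n=9(m+1)$. We say that a large number $R$ is \emph{good} if
$$
a:=G(R^n)^{-1/2}\geq1/R.
$$
We will use twice the following observation. If $\mu$ is a nondecreasing function and $\beta>0$, then
\begin{equation}\label{sum}
\mu(R^n)\geq\mu(R)+\beta a\log R\ \mbox{ for all good }R\quad\Longrightarrow\quad\mu\geq\beta n^{-2}\Lambda-\mbox{const}.
\end{equation}
Indeed, let $R_j=R_0^{n^j}$ with $R_0$ large, and $a_j=G(R_{j+1})^{-1/2}$. Whether or not $R_j$ is good, we have $\mu(R_{j+1})-\mu(R_j)\geq\beta(a_j-1/R_j)\log R_j$. Moreover, $\Lambda(R_{j+2})-\Lambda(R_{j+1})\leq n^2a_j\log R_j$ and $\sum(\log R_j)/R_j<\infty$. Summing over $j$ gives (\ref{sum}).\vspace{1.5ex}

\noindent{\it Proof of Theorem \ref{height}(a):} Let $f=\langle\varphi,e\rangle$ and $\mu(R)=\max_{B_R}f$. Take $R$ good and $p\in B_R$ with $f(p)=\mu(R)$. Let $\psi$ be given by Lemma \ref{potential} with $S=R^m$, and consider
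$$
U=f-\beta a(\psi+\nu^2)\quad\mbox{on }\bar B(p,S),
$$
where $\beta$ is a small absolute constant. At an interior maximum we would have $|\nabla f|\leq\beta(C_0+2)$, and hence $\nu^2\geq1/2$. But then (\ref{basic}) gives $\Delta U>-\beta aK(6\nu^2-3)\geq0$. So the maximum is attained at a boundary point $q$, and
$$
f(q)\geq f(p)+\beta a\big((3m/5-2C_0)\log R-1\big)\geq\mu(R)+\beta a\log R.
$$
The result follows from (\ref{sum}). \qed

Now let $\varphi_i\colon M_i\to\R^3$, $i=1,2$, be complete non-flat minimal surfaces with disjoint images. On $M_1\times M_2$ we define
$$
Y(p,q)=\varphi_1(p)-\varphi_2(q),\qquad u=|Y|,\qquad \delta(R)=\min_{B_R\times B_R}u>0.
$$
Our second ingredient says that the two surfaces stay apart on the scale of their curvature.

\begin{lemma}\label{separation}
There is an absolute constant $c_0>0$ with the following property. If $\rho$ is large, $1/\rho\leq a\leq1$, and $K_i\geq-a^{-2}$ on $B_{\rho^9}\subset M_i$ for $i=1,2$, then $\delta(\rho)\geq c_0a$.
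\end{lemma}

\noindent{\it Proof:} Dilate by $1/a$. Then $|K_i|\leq1$ on balls of radius at least $\rho^9$, and away from their boundaries the second fundamental forms have bounded derivatives. We work in this region. Let
$$
\Omega=\{(p,q): Y\perp T_qM_2,\ u\leq\epsilon_0\},
$$
where $\epsilon_0$ is a regular value of $u$ chosen between a small absolute constant and its double. Then $\Omega$ is a surface with boundary $\{u=\epsilon_0\}$ and it is immersed in $M_1$ by the projection. We give it the metric $g$ of $M_1$. Along unit speed curves of $\Omega$, the point $q$ moves with speed at most $2$. We may assume that $\delta(\rho)/a<\epsilon_0$. Replacing $q$ by the nearby foot of the perpendicular from $\varphi_1(p)$, we obtain $x_1\in\Omega$ with $u(x_1)\leq\delta(\rho)/a$. We must show that $u(x_1)\geq c$.

\emph{Step 1: a positive supersolution.} Locally on $\Omega$, the function $u$ is the restriction to $M_1$ of the signed distance to a piece of $M_2$. Since the surfaces are disjoint, it extends as a positive function with bounded Hessian to a ball of definite radius. Thus $|\nabla u|^2\leq Cu$.

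Let $\pm k$ be the principal curvatures of $M_2$ at $q$, where $k\geq0$. The ambient Hessian $B$ of the distance has eigenvalues $0$, $k/(1+ku)$ and $-k/(1-ku)$. As $M_1$ is minimal,
$$
\Delta u=-\frac{2k^2u}{1-k^2u^2}-\frac{B(\nabla u,\nabla u)}{1-|\nabla u|^2}.
$$
Put $f=\log(u/\epsilon_0)$. We obtain
$$
\Delta f\leq-2k^2-(1-Cu)|\nabla f|^2\quad\mbox{and}\quad|\nabla\Delta u|\leq C(ku+k|\nabla u|+|\nabla u|^2).
$$
Since $|\nabla u|=u|\nabla f|$, Bochner's formula gives
$$
\Delta|\nabla u|^2\geq2|\nabla^2u|^2-Cu^2(k^2+|\nabla f|^2).
$$
The second fundamental form $A_1$ of $M_1$ satisfies $\nabla^2u=B|_{TM_1}\pm\sqrt{1-|\nabla u|^2}\,A_1$. Hence $-K_1\leq\frac32k^2+C_1|\nabla^2u|^2$ for an absolute constant $C_1$.

Let $v=f-C_1|\nabla u|^2$, so that $|\nabla v-\nabla f|\leq Cu|\nabla f|$. For $\epsilon_0$ small, the above inequalities yield $\Delta v\leq\frac{10}9K_1-\frac9{10}|\nabla v|^2$. Therefore $w=e^{9v/10}$ satisfies
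\begin{equation}\label{super}
\Delta w\leq K_1w,\qquad 0<w\leq(u/\epsilon_0)^{9/10}\leq1.
\end{equation}
The metric $\tilde g=w^2g$ has curvature $\tilde K\geq|\tilde\nabla\log w|^2$. Also, there is an absolute constant $c_1>0$ such that $w\geq c_1$ within $\tilde g$-distance $c_1$ of $\partial\Omega$.

Fischer-Colbrie and Schoen \cite[Theorems 1 and 2]{FS} proved the following. If the inequality $\Delta w\leq Kw$ has a positive solution on every ball of a complete surface, then $\Delta w=Kw$ has a global positive solution; and this is impossible if the surface is conformally a disc. It is also impossible if the surface is conformally $\C$ and $0\not\equiv K\leq0$, by Liouville's theorem. Hence some fixed ball of $M_1$ carries no positive solution of (\ref{super}). For $\rho$ large, it follows that the ball of radius $3\rho/a$ in $M_1$ centered at the projection of $x_1$ cannot be lifted radially to the interior of $\Omega$. So there is $x_0\in\partial\Omega$ joined to $x_1$ by a path in $\Omega$ of $g$-length at most $3\rho^2$.

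\emph{Step 2: comparison of the two metrics.} Let $\gamma\colon[0,\ell]\to\Omega$ be a $\tilde g$-minimizing unit speed geodesic which starts on $\partial\Omega$ and has its open part in the interior. Set $y=\log w\circ\gamma$. By the second variation formula, $\int y'^2\phi^2\leq\int\phi'^2$ for all $\phi$ vanishing at both ends.

Given $s\in(c_1,\ell)$, take $\phi^2=t(\ell-t)/\ell$ on $[c_1,s]$ and let $\phi$ be linear on the two remaining intervals. With $I=\int_{c_1}^s\phi^{-2}$ we have $\int\phi'^2\leq2+I/4$. The Cauchy--Schwarz inequality gives $|y(s)-y(c_1)|\leq2+I/2$. As $e^I\leq C\ell^2/(\ell-s)$, we get
$$
1/w(\gamma(s))\leq C\ell/\sqrt{\ell-s}.
$$
Thus the $g$-length of $\gamma$ is at most $C\ell(1+\sqrt\ell)$.

The same bound holds for any $\tilde g$-shortest path in $\Omega$ starting at $x_0$, because such a path consists of arcs like $\gamma$ and of a part in $\partial\Omega$. Apply this to a $\tilde g$-shortest path from $x_0$ to the points at $g$-distance $\rho^8$, if there are any. We conclude that the closed $\tilde g$-ball of radius $\rho^5$ about $x_0$ is compact and lies in the region where our estimates hold.

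\emph{Step 3: a barrier.} Let $\sigma$ and $d$ be the $\tilde g$-distances in $\Omega$ to $\partial\Omega$ and to $x_0$. Since $\tilde K\geq0$, we have $\tilde\Delta\sigma\leq1/\sigma$ and $\tilde\Delta d\leq1/\sigma$ in the barrier sense. For the second inequality, note that the final portion of length $\sigma$ of a shortest path is a geodesic.

Let $h(s)=\log(\rho^3/s)+s/\rho^3-1$ for $s\leq\rho^3$, and $h(s)=0$ for $s\geq\rho^3$. Define
$$
V=h(\sigma)-\frac{d}{2\rho^3},\qquad E=\{\sigma\geq c_1,\ V\geq0\}.
$$
On $E$ we have $\sigma<\rho^3$ and $d\leq C\rho^3\log\rho$. So $E$ is compact, and $\tilde\Delta V\geq1/(2\sigma\rho^3)>0$ on it. As $w$ is superharmonic, the maximum principle gives $w\geq c_1V/h(c_1)$ on $E$.

If $\sigma(x_1)<c_1$, then $w(x_1)\geq c_1$. Otherwise, $\sigma(x_1)\leq d(x_1)\leq3\rho^2$ implies $V(x_1)\geq\frac12\log\rho$, while $h(c_1)\leq4\log\rho$. In both cases $w(x_1)\geq c_1/8$, and (\ref{super}) completes the proof. \qed

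\noindent{\it Proof of Theorem \ref{main}:} Clearly (b) implies (c), and (c) implies (d). That (d) implies (a) follows from Theorem \ref{height}(b), which is proved below.

Assume (a), and take two disjoint surfaces in $\mathcal M(G)$. If one of them is a plane, then the other is a parallel plane by Theorem \ref{height}(a). Suppose that both are non-flat. We will find $\beta>0$ such that
\begin{equation}\label{descent}
\delta(R^n)\leq\delta(R)-\beta a\log R\quad\mbox{for all good }R.
\end{equation}
By (\ref{sum}) applied to $-\delta$, this contradicts $\delta>0$.

Take $p_i\in B_R\subset M_i$ with $u(p_1,p_2)=u_0:=\delta(R)$. Let $\psi_i$ be given by Lemma \ref{potential} with $S=R^m$. On $Q=\bar B(p_1,S)\times\bar B(p_2,S)$ we have $u\geq c_0a$, by Lemma \ref{separation} with $\rho=R^{m+1}$. Put
$$
\kappa=\beta a,\quad u_1=u_0+\kappa\log R,\quad F(u)=2\sqrt{u_1u},\quad\omega=Y/u,\quad\nu_i=\langle N_i,\omega\rangle,
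$$
and consider a point where
$$
U=F(u)+\kappa\,(\psi_1+\nu_1^2+\psi_2+\nu_2^2)
$$
attains its minimum on $Q$. Comparing with $(p_1,p_2)$, we find there $F(u)\leq F(u_0)+m\kappa\log R\leq(m+2)u_1$. Also $uF'(u)=\sqrt{u_1u}\geq c_0a$. So, if $\beta\leq c_0/8$, then
\begin{equation}\label{Fprime}
F'\geq1/m\quad\mbox{and}\quad F'\geq8\kappa/u.
\end{equation}

We claim that the point is not interior. Suppose that it is, and let $t=\max_i\sqrt{1-\nu_i^2}$. From $\nabla U=0$ we get $F't\leq C\beta+4\kappa t/u$. By (\ref{Fprime}), this gives $t\leq Cm\beta$, which is as small as we wish. Choose the signs of $N_1$ and $N_2$ so that both are within $2t$ of $\omega$.

Let $e$ be a unit vector lying in both tangent planes and let $e_i=N_i\times e$. Denote by $\mathcal L$ the sum of the second derivatives along the two geodesics of $M_1\times M_2$ with velocities $(e,e)$ and $(e_1,e_2)$. On functions of one factor $\mathcal L$ is the Laplacian, and hence $\mathcal LY=0$. The derivative of $Y$ is zero in the first direction and equals $\xi=(N_1-N_2)\times e$ in the second.

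The vector $\xi$ is parallel to $N_1+N_2$. So its component $\xi^\perp$ orthogonal to $\omega$ satisfies $|\xi^\perp|\leq Ct|\xi|$. Since $F''=-F'/2u$, we obtain
$$
\mathcal LF(u)=F'\frac{|\xi^\perp|^2}u+F''\langle\xi,\omega\rangle^2\leq-\frac{F'|\xi|^2}{4u}\leq-2\kappa\frac{|\xi|^2}{u^2}.
$$
The first derivatives of $\omega$ in the two directions are bounded by $Ct|\xi|/u$, and $|\mathcal L\omega|\leq Ct|\xi|^2/u^2$. Hence, by (\ref{basic}),
$$
\mathcal L(\psi_i+\nu_i^2)<K_i(6\nu_i^2-3)+Ct\Big(|K_i|+\frac{|\xi|^2}{u^2}\Big).
$$
For $\beta$ small these inequalities add up to $\mathcal LU<0$, and the claim follows.

The minimum is thus attained on $\partial Q$. By Lemma \ref{potential}, at that point
$$
F(u)\leq F(u_0)-\kappa\big((m/5-4C_0)\log R-2\big)\leq F(u_0)-4\kappa\log R,
$$
that is, $\sqrt u\leq\sqrt{u_0}-2\kappa(\log R)/\sqrt{u_1}$. The right hand side must be positive, which forces $u_0\geq\kappa\log R$ and hence $u_1\leq2u_0$. Therefore $u\leq\sqrt{uu_0}\leq u_0-\kappa\log R$, and (\ref{descent}) follows. \qed

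It remains to construct the examples. The ingredient here is a weighted estimate for $\bar\partial$, obtained from a standard kernel. The hyperbolic metric is normalized to have curvature $-1$.

\begin{lemma}\label{dbar}
Let $W>0$ be a function on $\D$ whose logarithm is $\frac14$-Lipschitz in the hyperbolic metric. If $f$ is smooth and $|f|\leq W(1-|\zeta|^2)^{-3/2}$, then $h_{\bar\zeta}=f$ has a solution with $|h|\leq CW(1-|\zeta|^2)^{-1/2}$.
\end{lemma}

\noindent{\it Proof:} Take
$$
h(\zeta)=\frac1\pi\int_\D\frac{1-|\xi|^2}{1-\bar\xi\zeta}\,\frac{f(\xi)}{\zeta-\xi}\,dA(\xi).
$$
By hypothesis, $W(\xi)^4/W(\zeta)^4\leq4|1-\bar\xi\zeta|^2/\big((1-|\xi|^2)(1-|\zeta|^2)\big)$. Hence
$$
|h(\zeta)|\leq\frac{CW(\zeta)}{(1-|\zeta|^2)^{1/4}}\int_\D\frac{(1-|\xi|^2)^{-3/4}}{|1-\bar\xi\zeta|^{1/2}|\zeta-\xi|}\,dA(\xi).
$$
The last integral is at most $C(1-|\zeta|^2)^{-1/4}$. This is immediate on the set $|\zeta-\xi|\leq\frac12|1-\bar\xi\zeta|$. On the complement it follows from the estimate \cite[Proposition 1.4.10]{Ru} for $\int(1-|\xi|^2)^{-3/4}|1-\bar\xi\zeta|^{-3/2}$. \qed

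\noindent{\it Proof of Theorem \ref{height}(b):} We use a small absolute constant $\eta$ and a large number $T=T(\eta,G)$. Until the last paragraph, the constants $c,C$ do not depend on $\eta$, $T$ or $G$.

\emph{Step 1: the two scales.} Let $\alpha(y)=G(e^y)^{-1/2}$ and $\tilde\alpha(x)=2x^{-2}\int_0^xy\,\alpha(y)\,dy$. Since $\alpha$ is nonincreasing,
$$
\alpha\leq\tilde\alpha\leq1,\qquad0\leq-\tilde\alpha'\leq2\tilde\alpha/x,\qquad\int_0^x\tilde\alpha\leq2\Lambda(e^x).
$$
For $\tau\geq0$ we define the size $a$ of the necks and their spacing $b$ by
$$
a(\tau)=\tilde\alpha(\log(\tau+T)),\qquad b(\tau)=\eta(\tau+T).
$$
Define also $\varepsilon=a/b$, and $L>0$ by $\cosh L=1/\varepsilon$. For $T$ large we have $\varepsilon\leq\eta$ and $1\leq L\leq2\log(\tau+T)$. Hence
\begin{equation}\label{scales}
b'=\eta,\qquad0\leq-a'L\leq4\eta\varepsilon,\qquad|(aL)'|\leq C\varepsilon.
\end{equation}
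Moreover,
\begin{equation}\label{scales2}
a(\tau)^{-2}\leq G(\tau+T),\qquad I(\tau):=\int_0^\tau\varepsilon\leq\frac2\eta\Lambda(\tau+T).
\end{equation}

\emph{Step 2: the model.} Remove from the $\xi$-plane $\C$ the open unit discs centered at the points of $10\mathbb Z^2$, and let $P$ be the universal cover of what remains. The squares of the lattice, with their corners removed, lift to \emph{cells} of $P$. The adjacency graph of the cells is the $4$-regular tree.

The quotient of the perforated plane by $10\mathbb Z^2$ is a torus with a hole. Let $Z$ be the universal cover of its double. Then $Z$ is a union of copies of $P$, called \emph{sheets}, glued along their boundary lines, called \emph{seams}. A sheet is positive or negative according to the half of the double that it covers.

On both sides of a seam we translate $\xi$ and write $\xi=\varrho e^{i\theta}$, with $1\leq\varrho<5$ and $\theta\in\R$. Conditions such as $\varrho>3$ are understood to hold also outside these collars. The \emph{vertices} are the points of the seams with $\theta\in2\pi\mathbb Z$.

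Fix a smooth partition of unity $\{\chi_v\}$ on $Z$, indexed by the vertices and invariant under deck transformations, with the following properties. The support of $\chi_v$ is compact and lies in the two sheets that contain $v$. On the collar $\varrho\leq4$ of a seam, $\chi_v$ vanishes unless $v$ lies on that seam, and in that case it is a function of $\theta$ supported in $|\theta-\theta(v)|<2\pi$. In particular $\chi_v(v)=1$.

Join consecutive vertices of a seam by a \emph{short edge}. Join any other two vertices whose supports meet by a \emph{long edge}. The ends of a long edge can be connected within one sheet by a path of $\xi$-length at most $C$.

Fix a vertex $v_0$ and leave it at time $0$. If we enter an edge at time $\tau$, crossing it takes time $a(\tau)$ when it is short and $b(\tau)$ when it is long. Let $\tau_v$ be the earliest time of arrival at $v$. Only finitely many paths end before a given time, so optimal paths exist and $\tau_v\to\infty$. The functions $\tau+a(\tau)$ and $\tau+b(\tau)$ are increasing, so initial parts of optimal paths are optimal.

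Define functions on $Z$ by
$$
\tau=\sum\tau_v\chi_v,\quad a=\sum a(\tau_v)\chi_v,\quad b=\sum b(\tau_v)\chi_v,\quad\varepsilon=a/b,\quad\cosh L=1/\varepsilon.
$$
By (\ref{scales}), $a$ and $b$ agree with $a(\tau)$ and $b(\tau)$ up to a factor $2$. On the sheets, their derivatives of order $j\geq1$ with respect to $\xi$ satisfy
\begin{equation}\label{sheet}
|D^j\log a|+|D^j\log b|\leq C_j\eta,\qquad|D\tau|\leq Cb.
\end{equation}
On the collars $\varrho\leq4$ these functions depend only on $\theta$, and only short edges are involved. There we have the better bounds
\begin{equation}\label{collar}
L|D^j\log a|+|D^j\log b|\leq C_j\eta\varepsilon,\qquad|D\tau|\leq Ca.
\end{equation}

\emph{Step 3: an approximate solution.} We claim that each sheet carries a closed complex $1$-form $\omega$ such that $\omega=d(b\xi)$ for $\varrho\leq3$ and $\omega-b\,d\xi=O(\eta b)$ in $C^1$.

Start with $\omega_0=b\,d\xi+\chi_0(\varrho)\,\xi\,db$, where $\chi_0=1$ for $\varrho\leq7/2$ and $\chi_0=0$ for $\varrho\geq4$. Then $d\omega_0$ is supported in $\varrho\geq7/2$ and is $O(\eta b)$ in every $C^j$. Use an invariant partition of unity to write $d\omega_0=\sum\Theta_Q$, with $Q$ running over the cells. Let $\mu_Q$ be an invariant family of $2$-forms of integral one, supported near the centers of the cells.

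Choose a root in the tree of cells and put $F_Q=0$ there. For each child $Q'$ of a cell $Q$, let $F_{Q'}$ be $F_Q+\int\Theta_Q$ divided by the number of children of $Q$. There are at least three children, and $b$ changes by a factor less than $2$ between adjacent cells. So $|F_Q|\leq C\eta b$ by induction. Now
$$
d\omega_0=\sum_Q\Big(\Theta_Q+F_Q\mu_Q-\sum_{Q'}F_{Q'}\mu_{Q'}\Big).
$$
Each term has integral zero. Up to a deck transformation, it is supported in a fixed compact subset of a fixed bounded connected open subset of $\{\varrho>3\}$. By the Poincar\'e lemma with compact supports, it equals $d\vartheta_Q$, where $\vartheta_Q$ is supported in that open set and is $O(\eta b)$ in $C^1$. Then $\omega=\omega_0-\sum\vartheta_Q$ proves the claim.

Cut $Z$ along each seam and insert a \emph{neck} $\{(t,\theta):|t|\leq L(\theta)\}$. Extend $t$ to the two collars by $a\cosh t=b\varrho$, giving $t$ the sign of the sheet. We obtain a smooth simply connected surface $\Sigma$, which we orient so that all the charts $(t,\theta)$ are positive. The functions $\chi_v,\tau,a,b$ extend to the necks as functions of $\theta$, and $\tau$ is proper on $\Sigma$.

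Let $\mathcal C=(e^{i\theta}\cosh t,\,t)\in\C\times\R$ be the catenoid. Let $\chi=\chi(\varrho)$ equal $1$ on the necks and for $\varrho\leq2$, and equal $0$ for $\varrho\geq3$. Define an $\R^3$-valued $1$-form on $\Sigma$ by
$$
\Psi=\chi\,a\,d\mathcal C+(1-\chi)(\omega,0).
$$
For $1\leq\varrho\leq3$ we have $a\,d\mathcal C-(\omega,0)=(-b\xi\,d\log a,\ a\,dt)$. So (\ref{collar}) gives
\begin{equation}\label{flat}
\Psi=(\omega,0)+O(a)\quad\mbox{in $C^1$ on the sheets.}
\end{equation}

Thus $g=\langle\Psi,\Psi\rangle$ is a Riemannian metric, and it makes $\Sigma$ a Riemann surface. Where $\chi=1$, the function $\zeta=t+i\theta$ is a conformal coordinate. On the sheets, $g/b^2$ is $C^1$-close to $|d\xi|^2$, so there are isothermal coordinates that are uniformly bi-Lipschitz with respect to $\xi$. Every point is the center of a conformal disc of definite radius of one of these two kinds. All estimates below refer to these charts. Writing $g=\lambda^2|d\zeta|^2$, we have $\lambda=a\cosh t$ on the necks and $cb\leq\lambda\leq Cb$ on the sheets.

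The $(1,0)$-form $\Phi=\Psi+i*\Psi$ is null and nowhere zero. As $\Sigma$ is simply connected, we can write $\Phi=\mathbf q(s)\,d\zeta$, where
$$
\mathbf q(s)=\big(s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2\big),\qquad|s|^2=\lambda,
$$
and $s\sqrt{d\zeta}$ is globally defined.

On a sheet, both $(\omega,0)$ and its conjugate form with respect to its own metric, namely $(\mp i\omega,0)$, are closed. Since $\Phi$ is a smooth homogeneous function of $\Psi$ of degree one, (\ref{flat}) gives $d\Phi=O(a)$. Equivalently, $|s||s_{\bar\zeta}|\leq Ca$. On a neck, by (\ref{collar}),
\begin{equation}\label{neck}
s=\pm i\sqrt{a/2}\,\big(e^{-\zeta/2},-e^{\zeta/2}\big),\qquad|(s_j)_{\bar\zeta}|\leq C\varepsilon|s_j|/L.
\end{equation}
Hence, on all of $\Sigma$,
\begin{equation}\label{error}
|s_{\bar\zeta}|\leq C\varepsilon\sqrt\lambda.
\end{equation}

\emph{Step 4: the hyperbolic metric.} We claim that $\Sigma$ is conformally a disc, and that its hyperbolic metric $\lambda_0|d\zeta|$ satisfies
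\begin{equation}\label{hyp}
c\leq\lambda_0\leq C\ \mbox{ on the sheets},\qquad\frac c{1+L-|t|}\leq\lambda_0\leq C\ \mbox{ on the necks}.
\end{equation}

Let $x$ be a point of a sheet, and let $D$ be the disc about $x$ with half the radius of its chart. Suppose that $f$ has compact support in $\Sigma$ and equals $1$ on $D$. Let $f_Q$ be its averages over the cells of that sheet. Poincar\'e's inequality gives
$$
|1-f_{Q_0}|^2+\sum_{Q\sim Q'}|f_Q-f_{Q'}|^2\leq C\int_\Sigma|\nabla f|^2,
$$
where $Q_0$ is a cell containing a definite portion of $D$. Since the tree is transient, the sum is at least $c|f_{Q_0}|^2$. So $D$ has capacity at least $c$, and $\Sigma$ is a disc.

Uniformize $\Sigma$ sending $x$ to $0$. By Koebe's theorem, the image of $D$ lies in the disc of radius $C\lambda_0(x)$ about $0$. The capacity bound then gives $\lambda_0(x)\geq c$. The upper bounds in (\ref{hyp}) follow from the Schwarz lemma.

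On a neck, put $y=1+L(\theta)\pm t$. By (\ref{collar}), $y|L''|\leq C\varepsilon L\leq1/2$, so that $-(\partial_t^2+\partial_\theta^2)\log y\geq1/(2y^2)$. For $c$ small, the metric $(c/y)|d\zeta|$ therefore has curvature at most $-1$, and it is at most $\lambda_0|d\zeta|$ on the boundary of the neck. Ahlfors' argument gives the same inequality inside: one compares with the hyperbolic metrics of an exhaustion of $\Sigma$ by discs, at a maximum point of the quotient. This proves (\ref{hyp}).

\emph{Step 5: the minimal surface.} Let $W=\varepsilon\sqrt b$. By (\ref{sheet}), (\ref{collar}) and (\ref{hyp}), the hyperbolic gradient of $\log W$ is at most $C\eta\leq1/4$. On the necks $\lambda/b\leq Ce^{|t|-L}$. So $\lambda/b\leq C\lambda_0^3$ everywhere, and (\ref{error}) implies
$$
|s_{\bar\zeta}|\leq CW\lambda_0^{3/2}.
$$
This inequality does not depend on the conformal chart. By Lemma \ref{dbar} and (\ref{hyp}), there is $h\sqrt{d\zeta}$, with $h=(h_1,h_2)$, such that $s-h$ is holomorphic and
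\begin{equation}\label{correction}
|h|\leq C\varepsilon\sqrt b\leq C\sqrt\varepsilon\,|s|\leq|s|/2.
\end{equation}
Then
$$
\varphi={\rm Re}\int_{v_0}\mathbf q(s-h)\,d\zeta
$$
is a conformal minimal immersion of $\Sigma$ whose metric is comparable to $g$.

Since $|D\tau|\leq C\lambda$ and $\tau$ is proper, $\varphi$ is complete, and $\tau\leq Cr$ for the distance $r$ to $v_0$. It is not flat, because $\Sigma$ is conformally a disc. The Cauchy estimates for $s-h$ in our charts give
\begin{equation}\label{curv}
|K|\leq\frac{4|(s-h)'|^2}{|s-h|^6}\leq\frac C{\lambda^2}\leq\frac C{a^2}\leq CG(Cr+T).
\end{equation}

\emph{Step 6: the height.} We have
$$
d\varphi_3-\Psi_3=2\,{\rm Re}\,\big((h_1h_2-s_1h_2-s_2h_1)\,d\zeta\big),
$$
and this form is bounded by $C\varepsilon\sqrt{b\lambda}$. Its integral is therefore $O(a)$ along any path of bounded length in the charts. The same holds along any segment $\theta={\rm const}$ of a neck, since $\int\sqrt\lambda\,dt\leq C\sqrt b$. We follow an optimal path from $v_0$ to a vertex, and split it into long edges and maximal runs of short edges.

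Consider a long edge from $v$ to $v'$. Go from $v$, where $t=0$, along $\theta={\rm const}$ to the common sheet, cross that sheet, and return to $t=0$ at $v'$. On the necks $\Psi_3=a\,dt$, and on the sheet $\Psi_3=O(a)$. Using (\ref{scales}), we get
\begin{eqnarray}
|\varphi_3(v')-\varphi_3(v)|&\leq&|(aL)(\tau_v)-(aL)(\tau_{v'})|+Ca(\tau_v)\nonumber\\
&\leq&Ca(\tau_v)\ \leq\ C\big(I(\tau_{v'})-I(\tau_v)\big).\label{long}
\end{eqnarray}

A run of short edges from $v$ to $v'$ corresponds to a segment $J$ of the line $t=0$ in a neck. On it, $\Psi_3=0$ and $|h_1h_2|\leq C\varepsilon a$. For the other two terms the pointwise bound is too weak, so we move the contour. Apply Stokes' theorem to $s_1h_2\,d\zeta$ on $\{\theta\in J,\ 0\leq t\leq L(\theta)\}$, and use (\ref{neck}), (\ref{correction}) and $h_{\bar\zeta}=s_{\bar\zeta}$. On the side $t=L$ we have
$$
|s_1h_2|\leq C\sqrt{a\varepsilon}\,\varepsilon\sqrt b=C\varepsilon a.
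$$
In the interior,
$$
|(s_1h_2)_{\bar\zeta}|\leq C\frac\varepsilon L\big(|s_1h_2|+|s_1s_2|\big)\leq C\frac{\varepsilon a}L.
$$
The two sides $\theta={\rm const}$ contribute at most $Ca(\tau_v)$. The term $s_2h_1$ is treated in the same way on $-L\leq t\leq0$. Along the run, $\tau$ increases by $a(\tau)$ in each turn. Hence
\begin{eqnarray}
|\varphi_3(v')-\varphi_3(v)|&\leq&Ca(\tau_v)+C\int_J\varepsilon a\,d\theta\nonumber\\
&\leq&Ca(\tau_v)+C\big(I(\tau_{v'})-I(\tau_v)\big).\label{short}
\end{eqnarray}

Unless the run starts at $v_0$, the term $a(\tau_v)$ in (\ref{short}) is dominated by the bound (\ref{long}) for the preceding long edge. Summing along the path gives $|\varphi_3(v)|\leq C(1+I(\tau_v))$ for every vertex $v$. For any point $x$ there is a vertex $v$ with $\chi_v(x)>0$ and $\tau_v\leq\tau(x)$, and then $|\varphi_3(x)-\varphi_3(v)|\leq C(aL)(\tau_v)$. By (\ref{scales}), we conclude that
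$$
|\varphi_3|\leq C\big(1+(aL)(0)+I(\tau)\big).
$$

We now let the constants depend on $\eta$, $T$ and $G$. Since $G\geq1$, we have $\Lambda(Cr+T)\leq\Lambda(1+r)+C$. So (\ref{scales2}) gives $|\varphi_3|\leq C(1+\Lambda(1+r))$. Finally, replace $\varphi$ by $A\varphi$ with $A$ large. This only changes the constant in the height estimate, while (\ref{curv}) becomes
$$
|K|\leq CA^{-2}\max\{G(2T),G(2Cr/A)\}\leq G(r).
$$
Thus $A\varphi\in\mathcal M(G)$. \qed

\noindent{\it Proof of Corollary \ref{cor}:} Apply Theorem \ref{main} to $G(t)=\max\{C,1\}\log^2(3+t)$ and to $G(t)=\log^{2+\epsilon}(3+t)$. \qed

\end{document}
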